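\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\DD}{\mathbb D}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\tr}{\top}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{The $p$-torsion of curves with small $a$-number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
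Fix a prime $p$ and an integer $a$. We ask how large $f$ must be for every Ekedahl--Oort type with $p$-rank $f$ and $a$-number at most $a$ to occur on a family of smooth curves of genus $g$ having the expected dimension.
For $a=2$ and $p\ge5$, we prove that there is no condition on $g$ or $f$.
For $a\ge3$ and every $p$, we prove that $f\ge(1-3/a)g+54\sqrt g$ is sufficient; this is best possible up to $O(\sqrt g)$.
The strata involved have codimension up to $3g-O(a\sqrt g)$ in $\cM_g$.
The proofs smooth a curve with many supersingular elliptic tails. The $p$-torsion of the smoothing is governed by explicit Frobenius-twisted moment equations, which we solve for $a\geq 3$ using stressed frameworks in three-space.
\end{abstract}

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$. There are $2^g$ possibilities for the $p$-torsion group scheme of a principally polarized abelian variety of dimension $g$ over $k$. They are indexed by the Ekedahl--Oort types $\mu=[\mu_1,\dots,\mu_a]$, with $g\ge\mu_1>\dots>\mu_a>0$. Here $a$ is the $a$-number and $f=g-\mu_1$ is the $p$-rank. The stratum of type $\mu$ has codimension $|\mu|=\sum\mu_i$ in $\cA_g$. One would like to know which strata contain Jacobians of smooth curves, and whether they meet the Torelli locus in the predicted dimension. We say that $\mu$ is \emph{realized in genus $g$} if the locus of smooth curves of type $\mu$ has a component of codimension exactly $|\mu|$ in $\cM_g$. This requires $|\mu|\le 3g-3$.

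Faber and van der Geer proved that the $p$-rank strata of $\cM_g$ have the predicted dimension \cite[Thm.~2.3]{FvdG}. Pries realized the types with $a$-number $1$ and $f\ge g-3$, and for $p \geq 5$ the type with $a$-number $2$ and $f=g-2$ \cite[Section 4]{P1}. Her argument is an induction in which $g-f$ stays fixed; see \cite[Thm.~6.4]{P2} and \cite{D} for later versions. It depends on initial cases in low genus, such as those for $g=4$ in \cite{Z,D}. Section 5.1 of \cite{P1} explains why such arguments do not reach strata of codimension $g$ or more. Many further types are known to occur on special curves, e.g., \cite{EP,PU}, and some are known not to occur \cite{E,Re}. See \cite{P3} for a recent survey.

In this paper, $g-f$ is allowed to grow linearly with $g$. The main results are these.

\begin{description}
\item[Theorem \ref{Ttwo}:] If $p\ge5$ and $g\ge2$, every type with $a$-number at most $2$ is realized in genus $g$.
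\item[Theorem \ref{Tmain}:] Let $p$ be any prime and let $a\ge3$. Every type with $a$-number at most $a$ and $p$-rank $f\ge(1-3/a)g+54\sqrt g$ is realized in genus $g$.
\item[Corollary \ref{Csharp}:] This bound on $f$ is best possible up to $O(\sqrt g)$, uniformly in $a$ and $p$.
\end{description}

The first theorem includes types of $p$-rank $0$ with codimension as large as $2g-1$. For $a=3$, the second theorem applies to every $p$-rank $f\ge54\sqrt g$.

The proofs start from a smooth curve $X_0$ with $a$-number $a$ and with the largest $p$-rank that this allows. We attach supersingular elliptic curves at $N$ points and smooth the nodes. Each tail contributes three parameters: its position, its Hasse invariant, and the smoothing parameter. After a blow-up, these become a scalar $c_i$ and a vector $v_i\in k^a$ of values of exact differentials on $X_0$. To leading order, the most special strata with $a$-number $a$ are then cut out by equations in the matrices
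\[
m_j=\sum_{i=1}^N c_i\,v_i\,\big(v_i^{(p^j)}\big)^{\tr},\qquad j=1,2,\dots
\]
For the sharp bound, nearly all $3N$ parameters have to be used in solving these equations. We arrange this by taking the $v_i$ to be the edges of polyhedra and the $c_i$ to be equilibrium stresses on them.

Section \ref{Sback} collects the facts that we need. Section \ref{Ssmooth} reduces the problem to the moment equations, and Section \ref{Ssolve} constructs solutions. The theorems are proved in Section \ref{Sresults}. Section \ref{Squest} describes what remains open.

\section{Background}\label{Sback}

\subsection{Notation and flatness}

Let $\cM_g$ and $\cA_g$ be the moduli stacks over $k$ of smooth curves of genus $g\ge2$ and of principally polarized abelian varieties of dimension $g$. Whether a type is realized depends only on $p$, so we may replace $k$ by a larger algebraically closed field at any time. For a matrix $A$, let $A^\tr$ be its transpose and let $A^{(q)}$ be the matrix of $q$th powers of its entries.

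We use the following standard facts repeatedly \cite[Sections 22, 23]{Mat}.

\begin{lemma}\label{Lflat}
\begin{description}
\item[(1)] If the fiber of a morphism $Y\to S$ of smooth varieties has codimension $\dim S$ at $y$, then the morphism is flat, and thus open, near $y$.
\item[(2)] Let $Y\to S$ be smooth with $S$ regular, and let $Z\subset Y$ be defined by $e$ equations. Suppose that, at $y \in Z$, the fiber of $Z$ has codimension $e$ in the fiber of $Y$. Then, near $y$, the map $Z\to S$ is flat and open and all its fibers have codimension $e$.
\end{description}
\end{lemma}

\subsection{Ekedahl--Oort types}

Write $\nu\subset\mu$ if $\nu_i\le\mu_i$ for all $i$, where missing parts are $0$. In this case, the stratum of $\mu$ in $\cA_g$ lies in the closure of the stratum of $\nu$ \cite[Prop.~11.1]{O2}. The type does not change if an ordinary factor is added to the group scheme. For $r\ge a$, let
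\[
\mu(r,a)=[r,r-1,\dots,r-a+1],\qquad\text{so that}\qquad|\mu(r,a)|=ar-a(a-1)/2 .
\]
Every type $\nu$ with $a$-number at most $a$ and $p$-rank at least $g-r$ satisfies $\nu\subset\mu(r,a)$.

Let $\cM_g^\mu\subset\cM_g$ be the locus of curves of type $\mu$. Since $\cA_g$ is smooth, each component of $\cM_g^\mu$ has codimension at most $|\mu|$.

\begin{lemma}\label{Ldown}
If $\mu$ is realized in genus $g$ and $\nu\subset\mu$, then $\nu$ is realized in genus $g$.
\end{lemma}

\begin{proof}
The strata of $\cA_g$ are the fibers of a faithfully flat morphism to a smooth Artin stack $\mathcal Z$ whose points are the types \cite[Thm.~1]{VW}. So the point $\mu$ has codimension $|\mu|$ in $\mathcal Z$ and is a specialization of the point $\nu$. Let $\Gamma$ be a component of $\cM_g^\mu$ of codimension $|\mu|$. By Lemma \ref{Lflat}(1), applied on smooth charts, $\cM_g\to\mathcal Z$ is flat on a neighborhood of a general point of $\Gamma$. The image of this neighborhood is open, so it contains $\nu$. By flatness, the fiber over $\nu$ has codimension $|\nu|$ there.
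\end{proof}

\subsection{Deformations of superspecial $p$-divisible groups}\label{Sdisplay}

Let $E$ be a supersingular elliptic curve and let $G_d=E[p^\infty]^d$, with the product polarization. This is the only principally quasi-polarized $p$-divisible group of dimension $d$ and $a$-number $d$ \cite[Section 6]{LO}. Its universal deformation in characteristic $p$ is given by an explicit display over $k[[T]]$, where $T=(T_{ij})$ is a generic symmetric $d\times d$ matrix \cite{NO}, \cite[Section 1]{O1}. We need three properties.

\begin{description}
\item[(a)] Direct sums of deformations correspond to block diagonal matrices.
\item[(b)] There is a basis $\omega_1,\dots,\omega_d$ of invariant differentials on $G_d$, one from each factor, for which the Kodaira--Spencer map at $T=0$ takes $\omega_i\omega_j$ to $\pm dT_{ij}$. We call this basis \emph{normalized}.
\item[(c)] At any geometric point of $\Spec k[[T]]$, the covariant Dieudonn\'e module of the $p$-torsion is the module $\DD(T)$ with basis $e_1,\dots,e_d,f_1,\dots,f_d$ and
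\[
Fe_j=f_j+\sum_iT_{ij}e_i,\qquad Ff_j=0,\qquad Ve_j=-f_j,\qquad Vf_j=\sum_iT_{ij}^{1/p}f_i .
\]
\end{description}
For (c) at non-closed points, one uses that the display of a $p$-divisible group commutes with base change \cite{Lau}. The $a$-number of $\DD(T)$ is the corank of $T$.

\subsection{The boundary of $\cM_g$}\label{Sbdry}

Let $X$ be a stable curve with smooth components, and let $\mathcal X\to\Spec R$ be its universal deformation in characteristic $p$. Near a node $\nu$, it has an equation $xy=t_\nu$. The formal completion of the Jacobian of $\mathcal X$ is an extension of a principally polarized abelian scheme $\mathcal B/R$ by a torus \cite[Chapters II, III]{FC}. Where all $t_\nu$ vanish, $\mathcal B$ is the product of the Jacobians of the components. The invariant differentials of $\mathcal B$ form the direct summand of $H^0(\mathcal X,\omega_{\mathcal X/R})$ consisting of the sections with no residue at the nodes. The Cartier operator preserves this summand and is bijective on the quotient in each fiber.

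Suppose that the local-local part of the $p$-divisible group of each component is superspecial or trivial, and choose normalized bases. Removing the multiplicative and \'etale parts of $\mathcal B[p^\infty]$ over $R$ leaves a deformation of some $G_d$. This gives a symmetric matrix $T$ with entries in the maximal ideal of $R$. The $a$-number of a fiber of $\mathcal X$ is the corank of $T$. If $X$ has compact type, then the type of a fiber is that of $\DD(T)$.

The next lemma is an algebraic form of Fay's first-order formula \cite[Chapter 3]{Fay}.

\begin{lemma}\label{Lfay}
Suppose $\omega_i$ and $\omega_j$ belong to different components $X'$ and $X''$ of $X$.
\begin{description}
\item[(1)] If removing the node $\nu$ disconnects $X'$ from $X''$, then $t_\nu$ divides $T_{ij}$.
\item[(2)] One can write $T_{ij}=\sum_\nu u_\nu t_\nu$. Restrict to the locus where no node is smoothed and the components are constant, so that only the points of attachment move. There $u_\nu=\pm\frac{\omega_i}{dx}(P)\frac{\omega_j}{dy}(Q)$ if $\nu$ joins $P\in X'$ to $Q\in X''$, and $u_\nu=0$ for all other $\nu$.
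\end{description}
\end{lemma}

\begin{proof}
Part (1) and the first claim in (2) follow from (a). On the locus in (2), $T=0$. By (b), $\pm u_\nu$ is the coefficient of $dt_\nu$ in the Kodaira--Spencer image of $\omega_i\omega_j$. For Jacobians, this image is the product $\omega_i\omega_j$ in $H^0(\mathcal X,\omega_{\mathcal X/R}^{\otimes2})\cong\Omega^1_R(\log \prod t_\nu)$; see \cite{OS} and \cite[III.9]{FC}. Under this isomorphism, the residue along $t_\nu=0$ is, up to sign, the coefficient of $(dx/x)^2$ at the node.

Extend $\omega_i,\omega_j$ to differentials on $\mathcal B$ which are supported on $X'$ and $X''$ when all $t_\nu=0$. Their product then has the form $\sum t_\nu\phi_\nu$, and $\pm u_\nu$ is the coefficient of $(dx/x)^2$ in $\phi_\nu$ at $\nu$. Near $\nu$, write $\omega_i=(\alpha x-\beta y+\cdots)dx/x$ and $\omega_j=(\alpha'x-\beta'y+\cdots)dx/x$, where the dots stand for higher powers of $x$ and of $y$. The constant term of the product is $-(\alpha\beta'+\beta\alpha')t_\nu$ modulo $t_\nu^2$. This gives the formula.
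\end{proof}

\section{Moments and a Smoothing Result}\label{Ssmooth}

\subsection{Reading the group scheme from $T$}

Work over an algebraically closed field. Parametrize $V\DD(T)$ by $y\mapsto\sum y_if_i$, and $F\DD(T)$ by $y\mapsto\sum\big(y_if_i+(Ty)_ie_i\big)$. Then $V$ acts on the first space, and $F$ on the second, by
\[
\psi(y)=(Ty)^{(1/p)}\qquad\text{and}\qquad\varphi(y)=(Ty)^{(p)} .
\]
Both parametrizations identify $V\DD(T)\cap F\DD(T)$ with $\ker T$, in the same way. Thus the type of $\DD(T)$ determines $\dim\ker\psi^n$. It also determines the dimensions of $\ker T\cap\im\psi^n$ and $\ker T\cap\im\varphi^n$, and whether these two spaces are equal. For large $n$, $\dim\ker\psi^n=\mu_1$.

Suppose that
\[
T=\begin{pmatrix}A&B^\tr\\B&D\end{pmatrix},
\]
where $A$ has size $a\times a$ and $D$ is invertible. The $a$-number equals $a$ exactly when $A=B^\tr D^{-1}B$. Define
\begin{equation}\label{EM}
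\Lambda_0=-D^{-1}B,\qquad\Lambda_j=D^{-1}\Lambda_{j-1}^{(p)},\qquad M_j=\delta_{j1}I_a+\Lambda_0^\tr\Lambda_{j-1}^{(p)}\qquad(j\ge1).
\end{equation}

\begin{lemma}\label{Lmoment}
Suppose $A=B^\tr D^{-1}B$ and $n\ge1$. Then $\dim\ker\psi^n=an$ if and only if $M_1=\dots=M_{n-1}=0$. In that case, after identifying $\ker T$ with $k^a$ by the first $a$ coordinates,
\[
\ker T\cap\im\psi^n=\{x: M_nx^{(p^n)}=0\},\qquad\ker T\cap\im\varphi^n=\{x: x^\tr M_n=0\}.
\]
\end{lemma}

\begin{proof}
Let $U_0=\binom{I_a}{\Lambda_0}$ and $U_j=\binom{0}{\Lambda_j}$ for $j\ge1$. The columns of $U_0$ are a basis of $\ker T$, and $M_j=U_0^\tr U_{j-1}^{(p)}$. Since $T$ is symmetric, $y\in\im\psi$ if and only if $U_0^\tr y^{(p)}=0$. Since $B^\tr=-\Lambda_0^\tr D$,
\[
TU_j=U_{j-1}^{(p)}-\binom{M_j}{0}\qquad(j\ge1).
\]

Suppose $M_1=\dots=M_{n-1}=0$. Then $\psi(U_jx^{(p)})=U_{j-1}x$ for $1\le j<n$. So the columns of $U_0,\dots,U_{n-1}$ are a basis of $\ker\psi^n$, and $\ker\psi^{n-1}\subset\im\psi$. The preimage of $U_0x$ under $\psi^{n-1}$ is $U_{n-1}x^{(p^{n-1})}+\ker\psi^{n-1}$. It meets $\im\psi$ if and only if $M_nx^{(p^n)}=0$, which is the first formula. Because $\dim\ker\psi^{n+1}=\dim\ker\psi^n+\dim(\ker T\cap\im\psi^n)$, the equivalence follows by induction on $n$.

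The nondegenerate pairing $\langle u,y\rangle=(u^{(p)})^\tr y$ satisfies $\langle u,\varphi y\rangle=\langle\psi u,y\rangle^p$. So $\im\varphi^n$ is the orthogonal complement of $\ker\psi^n$. Thus $U_0x\in\im\varphi^n$ if and only if $x^\tr M_j=0$ for all $j\le n$.
\end{proof}

We use two conditions on $M_n$, both of the form $M_n\in\Sigma$:
\begin{description}
\item[(I)] $\Sigma=\GL_a$;
\item[(II)] $a=2$ and $\Sigma=\{v\,(v^{(p^n)})^\tr: v\in k^2,\ v\ne0\}$.
\end{description}
Each $\Sigma$ is an orbit of $\GL_a$, so it is smooth and locally closed. It is stable under nonzero scalars and has codimension $0$ or $2$, respectively, in the space of matrices. In the situation of Lemma \ref{Lmoment}, (I) says that $\mu_1=an$, and (II) says that the two displayed spaces are the same line. In particular, whether $T$ satisfies
\begin{equation}\label{Econd}
A=B^\tr D^{-1}B,\qquad M_1=\dots=M_{n-1}=0,\qquad M_n\in\Sigma
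\end{equation}
depends only on the type of $\DD(T)$.

\subsection{Smoothing supersingular tails}

\begin{definition}
A \emph{seed} with $a$-number $a$ is a smooth curve $X_0$ of genus $g_0\ge2$ and type $\mu(a,a)$, at which the locus of curves with $a$-number at least $a$ has codimension $a(a+1)/2$ in $\cM_{g_0}$.
\end{definition}

The local-local part of the $p$-divisible group of a seed is $G_a$. A normalized basis $\omega_1,\dots,\omega_a$ is a basis of the kernel of the Cartier operator on $X_0$. Let $\cC$ be the smooth surface of nonzero tangent vectors to $X_0$. Define $v:\cC\to k^a$ by $v(\xi)=(\omega_1(\xi),\dots,\omega_a(\xi))^\tr$. For vectors $v_1,\dots,v_N\in k^a$ and scalars $c_1,\dots,c_N$, define the \emph{moments}
\[
m_j=\sum_{i=1}^Nc_i\,v_i\,\big(v_i^{(p^j)}\big)^\tr,\qquad\text{and let}\qquad m_j'=m_j+\delta_{j1}I_a .
\]
Taking $v_i=v(\xi_i)$, these are matrices of functions on $(\cC\times\Gm)^N$.

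\begin{proposition}\label{Psmooth}
Let $X_0$ be a seed and let $g=g_0+N$. Suppose that the locus
\[
m_1'=\dots=m_{n-1}'=0,\qquad m_n'\in\Sigma
\]
in $(\cC\times\Gm)^N$ has codimension $e=a^2(n-1)+\codim\Sigma$ at one of its points which lies over $N$ distinct points $P_1,\dots,P_N$ of $X_0$. In case (I), $\mu(an,a)$ is realized in genus $g$. In case (II), if $g=2n+1$, then $\mu(g,2)$ is realized in genus $g$.
\end{proposition}

\begin{proof}
Let $X$ be the stable curve obtained by attaching a copy of $E$ to $X_0$ at each $P_i$. Take $R$ and $T$ as in Section \ref{Sbdry}, with the block $A$ belonging to $X_0$ and the block $D$ to the tails. Let $d_i=D_{ii}$. By the Serre--Tate theorem, $d_i$ restricts to a local modulus of the $i$th tail. So $R=k[[b,z_i,d_i,t_i]]$, where $b$ stands for the $3g_0-3$ moduli of $X_0$ and $z_i$ is the position of $P_i$.

By Lemma \ref{Lfay}, $D_{ij}$ is divisible by $t_it_j$ for $i\ne j$, and the $i$th row of $B$ is $t_iu_i^\tr$ with $u_i\in R^a$. Modulo $(b,d,t)$, the vector $u_i$ is a unit times $v(\partial/\partial z_i)$. Modulo $(t)$, the matrix $A$ depends only on $b$. It vanishes in codimension $a(a+1)/2$ because $X_0$ is a seed.

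\smallskip
\emph{Step 1: a blow-up.} Let $R'$ be the quotient of $R[\epsilon,\rho_i^{\pm1},\tau_i^{\pm1}]$ by the relations
\[
d_i=\epsilon\rho_i^{1-p},\qquad t_i=-\epsilon\rho_i^{-p}\tau_i .
\]
Put $v_i=\tau_iu_i$ and $c_i=\rho_i^{-1-p}$. Choose $\rho_i^0,\tau_i^0\in k^*$ corresponding to the given point of $(\cC\times\Gm)^N$. Let $\tilde R$ be the completion of $R'$ at $(b,z,\epsilon,\rho-\rho^0,\tau-\tau^0)$. It is a power series ring in these $3g-2$ variables. The quotient $\tilde R/(b,\epsilon)$ is the complete local ring of $(\cC\times\Gm)^N$ at the given point. Since $R'[1/\epsilon]$ is \'etale over $R[\epsilon^{\pm1}]$ and all $t_i$ are units in it, there is a flat morphism
\[
\pi:\Spec\tilde R[1/\epsilon]\to\cM_g .
\]

\emph{Step 2: leading terms.} The matrix $D/\epsilon$ has entries in $\tilde R$ and is congruent to $\operatorname{diag}(\rho_i^{1-p})$ modulo $\epsilon$. So $\Lambda_0$ has entries in $\tilde R$, and its $i$th row is $\rho_i^{-1}v_i^\tr$ modulo $\epsilon$. By \eqref{EM} and induction, $\epsilon^{1+p+\dots+p^{j-1}}\Lambda_j$ has entries in $\tilde R$, and its $i$th row is $\rho_i^{-1}(v_i^{(p^j)})^\tr$ modulo $\epsilon$. Let $\tilde M_1=M_1$ and $\tilde M_j=\epsilon^{p+\dots+p^{j-1}}M_j$ for $j \geq 2$. Then
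\[
\tilde M_j\equiv m_j'\quad\text{and}\quad A-B^\tr D^{-1}B\equiv A(b)\pmod\epsilon .
\]

\emph{Step 3: dimensions.} Since $\Sigma$ is smooth and stable under scalars, conditions \eqref{Econd}, with $\tilde M_j$ in place of $M_j$, define a closed subscheme $Z\subset\Spec\tilde R$ by
\[
c=a(a+1)/2+e
\]
equations. It contains the closed point. The intersection $Z\cap\{\epsilon=0\}$ maps to $\{A(b)=0\}$, and its fiber over $b=0$ has dimension $3N-e$. So this intersection has dimension at most $3g-3-c$. Every component of $Z$ has dimension at least $3g-2-c$. Thus $Z$ has pure codimension $c$, and no component lies in $\{\epsilon=0\}$.

Let $\zeta$ be a generic point of $Z$ and let $\mu$ be the type of the smooth curve $\pi(\zeta)$. Conditions \eqref{Econd} depend only on the type, so $\pi^{-1}(\cM_g^\mu)\subset Z$. Therefore $\zeta$ is a generic point of $\pi^{-1}(\cM_g^\mu)$. By flatness, $\pi(\zeta)$ is the generic point of a component of $\cM_g^\mu$ of codimension $c$. In particular, $c\le|\mu|$.

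The $a$-number of $\mu$ is $a$. In case (I), $\mu_1=an$, so $\mu\subset\mu(an,a)$; also $|\mu(an,a)|=c$. In case (II), $\mu\subset\mu(g,2)$; also $|\mu(g,2)|=4n+1=c$. In both cases, the inclusion must be an equality.
\end{proof}

\section{Solving the Moment Equations}\label{Ssolve}

Throughout this section, $a\ge3$ and $\ell\ge4$ and $\kappa\ge1$ are integers. Let
\[
h=3\ell+1,\qquad J=3\kappa(2\ell-7),\qquad n=J+3\kappa(\ell-2)=9\kappa(\ell-3).
\]
Given smooth surfaces $S_1,\dots,S_N$ with morphisms $v_i:S_i\to k^a$, the moments are functions on $\prod(S_i\times\mathbb A^1)$. A \emph{null point} is a point of the locus $m_1=\dots=m_n=0$ at which this locus has codimension $a^2n$. This notion is unaffected by a change of basis of $k^a$. We first find a null point when the $S_i$ are planes, meaning two-dimensional subspaces of $k^a$. We then transfer it to a seed.

\subsection{A stressed framework}

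The notions of framework and equilibrium stress come from rigidity theory, see e.g., \cite{W}. No results from that subject are assumed.

Consider the directed graph with vertices $*$, $0$, and $1,\dots,\ell$, where the last $\ell$ labels are read cyclically. It has $\ell+1$ \emph{tree edges} $*\to i$, for $0\le i\le\ell$. It has $2\ell$ \emph{other edges} $0\to i$ and $i\to i+1$, for $1\le i\le\ell$. This is a bipyramid together with its axis, and it has $h$ edges.

Assign a vector $v_e\in k^3$ and a scalar $c_e$ to each edge. For $0\le i\le\ell$, and for each non-tree edge $e:i\to i'$, define
\[
q_i=v_{*i},\qquad w_e=c_ev_e,\qquad y_e=v_e-(q_{i'}-q_i),\qquad x_i=c_{*i}q_i+\sum_{e\text{ into }i}w_e-\sum_{e\text{ out of }i}w_e .
\]
The sums are over non-tree edges. The $y_e$ vanish when the $v_e$ are the edges of a polyhedron with vertices at the origin and the $q_i$. The $x_i$ vanish when the forces $c_ev_e$ are in equilibrium. Because Frobenius is additive, for all $j\ge0$,
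\begin{equation}\label{Ekey}
\sum_{\text{all }e}c_ev_e\big(v_e^{(p^j)}\big)^\tr=\sum_ix_i\big(q_i^{(p^j)}\big)^\tr+\sum_{\text{non-tree }e}w_e\big(y_e^{(p^j)}\big)^\tr .
\end{equation}
So all moments vanish if $x=y=0$. Also, taking $j=0$,
\begin{equation}\label{Esym}
\sum_i x_iq_i^\tr+\sum_e w_ey_e^\tr\quad\text{is always a symmetric matrix.}
\end{equation}
Superscripts denote coordinates. Thus $q^\alpha,x^\alpha\in k^{\ell+1}$ and $w^\alpha,y^\alpha\in k^{2\ell}$ for $\alpha=1,2,3$.

\begin{lemma}\label{Lframe}
There are planes $\Pi_e\subset k^3$, vectors $v_e\in\Pi_e$ with no zero coordinate, and scalars $c_e$, such that $x=y=0$ and the following hold.
\begin{description}
\item[(1)] The locus $x=y=0$ in $\prod_e(\Pi_e\times\mathbb A^1)$ has dimension at most $3$ at $(\tau v_e,\sigma c_e)_e$, for all $\sigma,\tau\in k^*$.
\item[(2)] For each $\alpha$ and each $\mathcal J\subset\{1,\dots,n\}$ of size $\ell-2$, the vectors $q^1,q^2,q^3$ and $(q^\alpha)^{(p^j)}$, $j\in\mathcal J$, form a basis of $k^{\ell+1}$.
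\item[(3)] For each $\alpha$ and each $\mathcal J\subset\{1,\dots,n\}$ of size $2\ell-7$, the vectors $w^1,w^2,w^3$ and $(w^\alpha)^{(p^{-j})}$, $j\in\mathcal J$, are linearly independent in $k^{2\ell}$.
\end{description}
\end{lemma}

\begin{proof}
Choose general points $q_0,\dots,q_\ell\in k^3$ and define the $v_e$ by $y=0$. For $1\le i\le\ell$, let $\Delta_i=\det(q_0,q_i,q_{i+1})$. Here and below, $i\pm1$ is read cyclically in $\{1,\dots,\ell\}$. Then
\[
\det(q_0,q_i,x_i)=c_{i-1,i}\Delta_{i-1}-c_{i,i+1}\Delta_i .
\]
So $x_1=\dots=x_\ell=0$ requires $c_{i,i+1}\Delta_i$ to be independent of $i$. Given this, there are unique $c_{*i}$ and $c_{0i}$ with $x_i=0$. Then $x_0$ is a multiple of $q_0$ by \eqref{Esym}, and there is a unique $c_{*0}$ with $x_0=0$. Thus the solutions $c$ of $x=0$ form a line whenever all $\Delta_i\ne0$. Choose the solution with $c_{i,i+1}=1/\Delta_i$. It has $c_{0i}=-\beta_i$, where $\beta_i$ and $\gamma_i$ are defined by
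\begin{equation}\label{Erec}
q_{i-1}/\Delta_{i-1}+q_{i+1}/\Delta_i=\gamma_iq_i+\beta_iq_0 .
\end{equation}

\begin{description}
\item[(1)] Choose general vectors $s_1,\dots,s_\ell \in k^3$. For $1\le i\le\ell$, and for $e$ equal to $*\to i$, $0\to i$, or $i\to i+1$, let $\Pi_e=\langle v_e,s_i\rangle$. Let $\Pi_{*0}$ be any plane containing $q_0$. The solutions of $y=0$ in $\prod\Pi_e$ form a vector space, and each is determined by its vertices $q_i'$. Suppose $q_0'=0$. Then $q_i'\in\Pi_{*i}\cap\Pi_{0i}=\langle s_i\rangle$ for all $i \geq 1$. Next, $q_{i+1}'-q_i'\in\Pi_{i,i+1}$. This plane contains $s_i$ but not $s_{i+1}$, so $q_{i+1}'=0$. The vector space therefore embeds in $\Pi_{*0}$ and has dimension at most $2$. Near the given point, the solutions of $x=0$ add one dimension.

\item[(2)] On $k^3$, the three coordinate functions and the $p^j$th powers of one of them are linearly independent. So the matrix of their values at $\ell+1$ general points is invertible.

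\item[(3)] The condition is open in $(q_i)$, so it suffices to show that it can be met for each $\alpha$ and $\mathcal J$. We may take $\alpha=3$ and $q_0=(0,0,1)^\tr$. Work over the field $K$ of rational functions in $q_1,\dots,q_\ell$, and let $z_i=q_i^3$. The entries of $w^3$ are $(z_{i+1}-z_i)/\Delta_i$ and $-\beta_i(z_i-1)$.

Consider the $2\ell-4$ entries with $2\le i\le\ell-1$, together with the $\ell+4$ functions $z_3,\dots,z_\ell$ and the coordinates of $q_1,q_2$. From them one recovers rationally, for $i=2,\dots,\ell-1$ in turn, first $\Delta_i$ and $\beta_i$, then $\gamma_i$ from the third coordinate of \eqref{Erec}, and then $q_{i+1}$. So these $3\ell$ functions generate $K$, and their differentials are a basis of $\Omega^1_{K/k}$. The differentials of the entries of $w^3$ thus span a space of dimension at least $2\ell-4$.

The vectors $w^1,w^2,w^3$ are independent, since the $q_{i+1}-q_i$ span three-space. List the remaining vectors in order of increasing $j$. Suppose $(w^3)^{(p^{-j})}$ is in the span of its predecessors over $\overline K$. Taking $p^j$th powers, $w^3$ lies in the span of at most $2\ell-5$ vectors with entries in $K^p$. So its entries satisfy $5$ independent linear relations with coefficients in $K^p$. Their differentials satisfy the same relations, which is a contradiction. \qedhere
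\end{description}
\end{proof}

\subsection{A null point on planes}

Index the coordinates of $k^a$ by $\ZZ/a$. For each $\theta=(i,d)\in(\ZZ/a)^2$, define a three-element set $L_\theta\subset\ZZ/a$ and a map $s_\theta:L_\theta\to L_\theta$ by
\[
\begin{array}{lcll}
(i,\ i+d,\ i+d-1)&\mapsto&(i+d,\ i,\ i)&\text{if }d\ne0,1,\\
(i,\ i+1,\ i+2)&\mapsto&(i+1,\ i,\ i+2)&\text{if }d=1,\\
(i,\ i+1,\ i-1)&\mapsto&(i,\ i+1,\ i)&\text{if }d=0.
\end{array}
\]
In each case, the three differences $s_\theta(\alpha)-\alpha$ are $d$, $-d$, and $1-d$. It follows that:
\begin{equation}\label{Edesign}
\text{for all }\alpha,\beta\in\ZZ/a,\text{ there are exactly three }\theta\text{ with }\alpha\in L_\theta\text{ and }s_\theta(\alpha)=\beta .
\end{equation}
Call a plane in $k^a$ \emph{admissible} if exactly three of the coordinate functions are nonzero on it.

\begin{proposition}\label{Pplanes}
There is a list of $a^2h$ admissible planes with the following property. If each is repeated $\kappa+2$ times, then there is a null point at which all $c_i$ and $v_i$ are nonzero, and the $\kappa+2$ vectors belonging to each plane span distinct lines.
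\end{proposition}

\begin{proof}
For each $\theta$, identify $k^3$ with $k^{L_\theta}\subset k^a$ and choose a general diagonal matrix $\lambda_\theta\in\GL_3$. The planes are the $\lambda_\theta\Pi_e$, with $\Pi_e$ as in Lemma \ref{Lframe}. A \emph{block} $b$ of kind $\theta$ is one of the $\kappa+2$ copies of $\prod_e(\lambda_\theta\Pi_e\times\mathbb A^1)$. It has dimension $3h=9\ell+3$. It carries functions $q_b^\alpha,w_b^\alpha,x_b^\alpha,y_b^\alpha$ for $\alpha\in\ZZ/a$, which are zero unless $\alpha$ is in $L_b:=L_\theta$.

Choose general $\sigma_b,\tau_b\in k^*$, and take as base point of the block $(\tau_b\lambda_\theta v_e,\ \sigma_b\tau_b^{-1}c_e)_e$. There $x_b=y_b=0$, while $q_b=\tau_b\lambda_\theta q$ and $w_b=\sigma_b\lambda_\theta w$. In Steps 1 and 2, select any $\kappa$ blocks of each kind and ignore the rest. By \eqref{Ekey}, the $(\alpha,\beta)$ entry of $m_j$ is
\begin{equation}\label{Eentry}
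\sum_bx_b^\alpha\cdot(q_b^\beta)^{(p^j)}+\sum_bw_b^\alpha\cdot(y_b^\beta)^{(p^j)} .
\end{equation}

\emph{Step 1: two linear systems.} Give $q_b$ and $w_b$ their values at the base point, and regard $x_b$ and $y_b$ as free variables. Each index lies in $L_b$ for exactly $3a\kappa$ blocks. For fixed $\alpha$, consider these linear forms in the $3a\kappa(\ell+1)$ coordinates of the $x_b^\alpha$:
\begin{equation}\label{EX}
x_b^\alpha\cdot q_b^\beta\quad(\alpha,\beta\in L_b),\qquad\qquad\sum_bx_b^\alpha\cdot(q_b^\beta)^{(p^j)}\quad(\beta\in\ZZ/a,\ J<j\le n).
\end{equation}
For fixed $\beta$, consider these linear forms in the $6a\kappa\ell$ coordinates of the $y_b^\beta$:
\begin{equation}\label{EY}
w_b^\alpha\cdot y_b^\beta\quad(\alpha,\beta\in L_b),\qquad\qquad\sum_b(w_b^\alpha)^{(p^{-j})}\cdot y_b^\beta\quad(\alpha\in\ZZ/a,\ 1\le j\le J).
\end{equation}
There are $3a\kappa(\ell+1)$ forms in \eqref{EX} and $3a\kappa(2\ell-4)$ forms in \eqref{EY}. We claim that each system is linearly independent.

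In \eqref{EX}, the forms on the left cut out a subspace of dimension $\ell-2$ for each block, which does not depend on $\lambda,\sigma,\tau$. We must show that the forms on the right are independent on the sum of these subspaces. This is an open condition which makes sense for arbitrary diagonal matrices $\lambda_\theta$. So we may test it when $\lambda_\theta$ has entry $1$ in position $s_\theta(\alpha)$ and zeros elsewhere. By \eqref{Edesign}, the system then splits according to $\beta$ into square systems, each involving $3\kappa$ blocks. Expand the determinant of one of these by blocks. The result is a sum over the partitions of $\{J+1,\dots,n\}$ into sets $\mathcal J_b$ of size $\ell-2$. The term for a partition is a constant times
\[
\prod_b\tau_b^{\sum_{j\in\mathcal J_b}p^j},
\]
and the constant is nonzero by Lemma \ref{Lframe}(2). Distinct partitions give distinct monomials. So the determinant is nonzero for general $\tau_b$.

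For \eqref{EY}, specialize $\lambda_\theta$ using $s_\theta(\beta)$, so that the system splits according to $\alpha$. Fix a partition of $\{1,\dots,J\}$ into sets $\mathcal J_b$ of size $2\ell-7$. By Lemma \ref{Lframe}(3), each block has a subspace of dimension $2\ell-7$ on which the forms on the left vanish and the forms with $j\in\mathcal J_b$ are independent. Restricting to these subspaces gives a square system. In its determinant, the monomial $\prod_b\sigma_b^{\sum_{j\in\mathcal J_b}p^{-j}}$ arises only from this partition and has nonzero coefficient. This proves the claim.

\smallskip
\emph{Step 2: the base point is a null point.} The equations $m_1=\dots=m_n=0$ number $a^2n$, which is $9\ell-27$ for each of the $a^2\kappa$ blocks. We add $30$ equations per block, all satisfied at the base point:
\begin{itemize}
\item Fifteen equations per block, namely the vanishing of $\sum_ix_iq_i^\tr$ and of the upper triangular part of $\sum_ew_ey_e^\tr$. By \eqref{Esym}, they imply that both $3\times3$ matrices vanish.
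\item For each $\beta$, the vanishing of $12a\kappa$ linear forms in the $y_b^\beta$ which complete \eqref{EY} to a basis. This is twelve equations per block.
\item Three equations per block which isolate the base point in the locus $x_b=y_b=0$. These exist by Lemma \ref{Lframe}(1).
\end{itemize}
The number of equations now equals the dimension. By Krull's theorem, it suffices to show that the base point is an isolated solution.

Consider a solution in $k[[s]]$ which specializes to the base point. Let $\xi$ and $\eta$ be the least valuations of a coordinate of the $x_b$ and of the $y_b$, respectively. Then $0<\xi,\eta\le\infty$. Use the values of $q_b$ and $w_b$ along this solution as coefficients in \eqref{EX} and in the completed system \eqref{EY}. By Step 1, both systems are invertible over $k[[s^{1/p^J}]]$.

The forms on the left of \eqref{EX} vanish. By \eqref{Eentry}, those on the right have valuation at least $p^{J+1}\eta$. So $\xi\ge p^{J+1}\eta$. The forms on the left of \eqref{EY}, and the completing forms, vanish. Taking $p^j$th roots in \eqref{Eentry} shows that those on the right have valuation at least $\xi/p^J$. So $\eta\ge\xi/p^J\ge p\eta$. This forces $\xi=\eta=\infty$. The solution thus lies in $x=y=0$, and it is constant by the last set of equations.

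\smallskip
\emph{Step 3: general position.} Now use all $\kappa+2$ blocks of each kind. Let $Z$ be the locus $m_1=\dots=m_n=0$, and project it to the product of two blocks of each kind. These blocks contribute nothing to the moments at the base point. So the fiber through the base point is the locus studied in Step 2. By Lemma \ref{Lflat}(2), near the base point, $Z$ has codimension $a^2n$ and the projection is flat. Hence a component of $Z$ through the base point dominates the product of any two blocks of the same kind. A general point of that component has the required properties.
\end{proof}

\subsection{A null point on a seed}

\begin{proposition}\label{Pseed}
Let $N=(\kappa+2)a^2h$ and $g_0\ge a^2-a+1+5a^2h$. After enlarging $k$, there is a seed $X_0$ of genus $g_0$ and $a$-number $a$, and a null point in $(\cC\times\Gm)^N$ lying over $N$ distinct points of $X_0$.
\end{proposition}

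\begin{proof}
\emph{Step 1: replacing planes by rational curves.} Start with the null point of Proposition \ref{Pplanes}. Let $\Pi$ be one of the $a^2h$ planes, and let $L\subset\ZZ/a$ be its set of three nonzero coordinates. Choose a general basis $u,u'$ of $\Pi$. On a copy $Z_\Pi$ of $\mathbb P^1$, consider the differentials
\[
\eta_\alpha=\left(\frac{u_\alpha}{(z-z_\alpha)^2}+\frac{u'_\alpha}{(z-z_\alpha')^2}\right)dz\quad(\alpha\in L),\qquad\eta_\alpha=0\quad(\alpha\notin L).
\]
They map the surface of nonzero tangent vectors to $Z_\Pi-\{z_\alpha,z_\alpha'\}$ into $k^a$. If all $z_\alpha=0$ and all $z_\alpha'=1$, this map has finite fibers, and its image is $\Pi-(\langle u\rangle\cup\langle u'\rangle)$. So the null point lifts to these surfaces, and it lies over distinct points of each $Z_\Pi$. Now vary the poles. By Lemma \ref{Lflat}(2), there is still such a null point, with all $c_i\ne0$, for some choice in which the six poles on each $Z_\Pi$ are distinct.

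\smallskip
\emph{Step 2: a stable curve.} Take copies $E_\alpha$ of $E$ for $\alpha\in\ZZ/a$, with normalized differentials $\omega_\alpha$. Join each pair of them by two nodes. Attach each $Z_\Pi$ to $E_\alpha$ at $z_\alpha$ and at $z_\alpha'$, for $\alpha \in L$. Use distinct points of the $E_\alpha$ for all of these nodes. The result is a stable curve of genus $a^2-a+1+5a^2h$. Add further nodes joining $E_0$ to $E_1$ to obtain a stable curve $X$ of genus $g_0$.

Let $R$ and the $a\times a$ matrix $T$ be as in Section \ref{Sbdry}. Modulo the $t_\nu$, the entry $T_{\alpha\alpha}$ is a local modulus of $E_\alpha$. For $\alpha\ne\beta$, Lemma \ref{Lfay}(2) shows that the linear term of $T_{\alpha\beta}$ is a combination of the $t_\nu$ for the nodes joining $E_\alpha$ to $E_\beta$. There are at least two such nodes, and all the coefficients are nonzero. So the locus $T=0$ is smooth of codimension $a(a+1)/2$. It contains an arc $\Spec k[[s]]\to\Spec R$ along which $t_\nu\equiv b_\nu s\bmod s^2$, with all $b_\nu\in k^*$. The constants $b_\nu$ for the nodes on the $Z_\Pi$ can be prescribed freely.

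Let $X_0$ be the geometric generic fiber over this arc. It is smooth. Since $T=0$, the $\omega_\alpha$ extend to differentials on $\mathcal B$ which are killed by the Cartier operator. Thus $X_0$ has $a$-number $a$ and $p$-rank $g_0-a$. Because $\Spec R\to\overline{\cM}_{g_0}$ is flat, $X_0$ is a seed.

\smallskip
\emph{Step 3: limits of the differentials.} The extended $\omega_\alpha$ vanishes on $Z_\Pi$. So $\omega_\alpha/s$ restricts to a differential on $Z_\Pi$ which is regular away from the nodes. Consider a node $xy=t_\nu$, with $x$ a coordinate at $P\in E_\beta$ and $y$ a coordinate on $Z_\Pi$. There is no residue, so $\omega_\alpha=\sum_{i\ge1}(f_ix^i+g_iy^i)\,dx/x$, with $f_i\in k[[s]]$ and $g_i\in sk[[s]]$. Substituting $x=t_\nu/y$ shows that the polar part of $\omega_\alpha/s$ on $Z_\Pi$ is
\[
-b_\nu\,\frac{\omega_\alpha}{dx}(P)\,\frac{dy}{y^2}.
\]
This is zero if $\beta\ne\alpha$. If $\beta=\alpha$, it is a double pole with no residue, and its coefficient can be any element of $k^*$. So the $b_\nu$ can be chosen such that $\omega_\alpha/s$ restricts to $\eta_\alpha$ on every $Z_\Pi$.

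Remove the $E_\alpha$ from the total space of the family. What remains is smooth over $k[[s]]$, and the $\omega_\alpha/s$ map its nonzero relative tangent vectors to $k^a$. Step 1 gives a null point in the special fiber. By Lemma \ref{Lflat}(2), there is one in the generic fiber, with distinct points and nonzero $c_i$. Finally, the $\omega_\alpha/s$ differ from a normalized basis for $X_0$ only by a change of basis of $k^a$.
\end{proof}

\section{Results for the Case of Small $a$-Number}\label{Sresults}

\subsection{Every type with $a$-number at most $2$ is realized}

When $a=2$, the moment equations can be solved two tails at a time, and Section \ref{Ssolve} is not needed.

\begin{theorem}\label{Ttwo}
Let $p\ge5$ and $g\ge2$. Every Ekedahl--Oort type $\mu$ with $a$-number at most $2$ is realized in genus $g$. So there is a family of smooth curves of genus $g$ and type $\mu$ with $3g-3-|\mu|$ moduli.
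\end{theorem}

\begin{proof}
By Lemma \ref{Ldown}, it suffices to realize $\mu(g,2)$. Since $p\ge5$, there is a superspecial curve $X_0$ of genus $2$ \cite{IKO}. There are only finitely many, so it is a seed. The map $v:\cC\to k^2-\{0\}$ is surjective with finite fibers. It therefore suffices to check the hypothesis of Proposition \ref{Psmooth} for vectors $v_i\in k^2$ spanning distinct lines, and scalars $c_i\in k^*$.

Let $q=p^n$ and $H\in\GL_2(k)$, and consider the equation
\begin{equation}\label{Elang}
H+c\,v\,(v^{(q)})^\tr+c'v'\,(v'^{(q)})^\tr=0 .
\end{equation}
After rescaling $v$ and $v'$ so that $c=c'=1$, it reads $G\,(G^{(q)})^\tr=-H$ for $G=(v\ v')$. By the Lang--Steinberg theorem, the solutions $G$ form one coset of the finite unitary group $U_2(q)$. So the solutions of \eqref{Elang} have dimension $2$. Their pairs of lines $\{\langle v\rangle,\langle v'\rangle\}$ correspond to the orthogonal pairs of non-isotropic lines in a Hermitian plane over $\mathbb F_{q^2}$. There are $(q^2-q)/2$ such pairs, and they are disjoint. In particular, there is a solution avoiding any given set of $2n-2$ lines.

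\smallskip
\emph{The case $g=2n$.} We prove by induction on $n$ that the hypothesis holds in case (I) with $N=2n-2$. For $n=1$ this is true, since $m_1'=I_2$. Suppose it holds for $n$ at a point $y_0$, and let $y$ vary near $y_0$. Add two tails with data $(s^{q+1}c,\,s^{-1}v)$ and $(s^{q+1}c',\,s^{-1}v')$. They contribute $s^{q-p^j}m_j^*$ to the $j$th moment, where $m_j^*$ is the $j$th moment of $(c,v),(c',v')$. The equations for $n+1$ are
\[
m_j'(y)+s^{q-p^j}m_j^*=0\qquad(1\le j\le n).
\]
These make sense at $s=0$. There they consist of the old equations together with \eqref{Elang} for $H=m_n'(y)$. Choose a solution with $y=y_0$ for which all the lines are distinct. The locus has codimension $4n$ at this solution, and $m_{n+1}^*$ is invertible because $v$ and $v'$ are independent. By Lemma \ref{Lflat}(2), there is a solution with $s\ne0$ at which the codimension is $4n$, the lines are distinct, and $m_{n+1}^*+s^{pq-q}m_{n+1}'(y)$ is invertible. This last matrix is $s^{pq-q}$ times the new $m_{n+1}'$, which completes the induction. By Proposition \ref{Psmooth}, $\mu(2n,2)$ is realized in genus $2n$.

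\smallskip
\emph{The case $g=2n+1$.} Take the point $y_0$ for $n$, and add one tail $(c,v)$. In case (II), the condition $m_n'(y)+c\,v\,(v^{(q)})^\tr\in\Sigma$ says that $(c,v)$ extends to a solution of \eqref{Elang} with $H=m_n'(y)$. For each $y$ near $y_0$, these pairs $(c,v)$ form a nonempty set of dimension $1$, and so of codimension $2$. The line $\langle v\rangle$ can be chosen distinct from the others. Now apply Proposition \ref{Psmooth}.
\end{proof}

Taking $\mu=[g-f,1]$ extends \cite[Cor.~4.5(2)]{P1} from $f=g-2$ to all $p$-ranks.

\begin{corollary}
If $p\ge5$ and $0\le f\le g-2$, the locus of smooth curves of genus $g$ with $p$-rank $f$ and $a$-number $2$ has a component of dimension $2g-4+f$.
\end{corollary}

\subsection{The case of $a$-number at least $3$}

\begin{theorem}\label{Tmain}
Let $p$ be any prime and let $a\ge3$. Every Ekedahl--Oort type with $a$-number at most $a$ whose $p$-rank $f$ satisfies
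\[
g-f\le\frac{3g}{a}-54\sqrt g
\]
is realized in genus $g$.
\end{theorem}

\begin{proof}
First let $\ell,\kappa,h,n$ be as in Section \ref{Ssolve}, and suppose that
\begin{equation}\label{Egenus}
g\ge a^2\big(1+(\kappa+7)h\big).
\end{equation}
Proposition \ref{Pseed} gives a seed of genus $g-N$ and a null point in $(\cC\times\Gm)^N$. By Lemma \ref{Lflat}(1), the map $(m_1,\dots,m_n)$ is flat on a neighborhood of this point, in which the $P_i$ remain distinct. The image of the neighborhood is open and contains $0$. So it contains $(-\lambda I_a,0,\dots,0,\lambda I_a)$ for some $\lambda\in k^*$. Dividing all $c_i$ by $\lambda$ gives a point with $m_1'=\dots=m_{n-1}'=0$ and $m_n'=I_a$, at which the map is still flat. By Proposition \ref{Psmooth}, $\mu(an,a)$ is realized in genus $g$.

By Lemma \ref{Ldown}, it remains to choose $\ell$ and $\kappa$ so that \eqref{Egenus} holds and $an\ge g-f$. Let $\gamma=\sqrt g/a$. The hypothesis says that $0\le g-f\le a(3\gamma^2-54\gamma)$, so $\gamma\ge18$. Choose $h=3\ell+1$ with $\gamma\le h<\gamma+3$. Let $u=\lfloor(\gamma^2-1)/h\rfloor$ and $\kappa=u-7$. Then $\ell\ge6$ and $\kappa\ge1$, and \eqref{Egenus} holds. Using $uh>\gamma^2-1-h$ and $u<\gamma$,
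\[
n=3(u-7)(h-10)>3\gamma^2-24h-30\gamma+207>3\gamma^2-54\gamma .\qedhere
\]
\end{proof}

Let $r_p(g,a)$ be the largest $r\le g$ such that every type with $a$-number at most $a$ and $p$-rank at least $g-r$ is realized in genus $g$.

\begin{corollary}\label{Csharp}
For all primes $p$, all $g\ge2$, and all $a\ge3$,
\[
\frac{3g}{a}-54\sqrt g-1<r_p(g,a)<\frac{3g}{a}+\sqrt{6g}.
\]
If $p\ge5$, then $r_p(g,2)=g$.
\end{corollary}

\begin{proof}
Only the upper bound remains to be shown. Let $r=r_p(g,a)$ and $b=\min(a,r)$. We may assume $r \geq 1$. Since $\mu(r,b)$ is realized, $br-b(b-1)/2\le3g-3$. As $r\ge b$, this gives $b<\sqrt{6g}$. If $b=r$, we are done. If $b=a$, then $r<3g/a+a/2$.
\end{proof}

\section{Questions and limitations}\label{Squest}

\subsection{What the method does not give}

The construction produces one component of the expected dimension for each type. It gives no information about other components, and it does not show that the intersection with the Torelli locus is reduced. In particular, it does not prove \cite[Conjecture 3.6]{P1}, which concerns every component of the $p$-rank strata of $\cM_g$ and of the hyperelliptic locus.

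The upper bound in Corollary \ref{Csharp} concerns families of the expected dimension. It does not rule out special curves whose type has codimension greater than $3g-3$.

\subsection{Remaining types}

For $a\ge3$, the seeds of Proposition \ref{Pseed} have positive $p$-rank, and so do the curves built from them. Also, Theorem \ref{Tmain} reaches a type $\mu$ only through a type $\mu(r,a)$ containing it. This is wasteful when the parts of $\mu$ have very different sizes.

\begin{question}
For fixed $p$ and large $g$, is every type with $a$-number $3$ realized in genus $g$? More generally, is every type with $|\mu|\le3g-3$ realized?
\end{question}

\subsection{The primes $2$ and $3$}

The hypothesis $p\ge5$ cannot be dropped from Theorem \ref{Ttwo}, since there is no superspecial curve of genus $2$ when $p=2$ or $p=3$ \cite{IKO}.

\begin{question}
If $p=2$ or $p=3$, is $[g,g-1]$ realized in genus $g$ for all large $g$?
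\end{question}

\end{document}
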